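\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem*{theointro}{Theorem}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{propo}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{remark}
\newtheorem{ex}[theo]{Example}
\numberwithin{equation}{section}
\def\C{\mathbb{C}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\HH{\mathbb{H}}
\def\cA{\mathcal{A}}
\def\cP{\mathcal{P}}
\def\cO{\mathcal{O}}
\def\vol{\operatorname{vol}}
\def\Span{\operatorname{span}}

\begin{document}

\title[Degree growth, flows and the Serre problem]{Degree growth of polynomial automorphisms, holomorphic flows and the Serre problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be a polynomial automorphism of $\C^n$, with $n$ arbitrary. We prove that the flat $\C^n$-bundle over $\C^\times$ with monodromy $F$ is Stein if and only if the dynamical degree of $F$ is $1$, and we give a quantitative version over every annulus. The first part of the paper concerns the growth of plurisubharmonic functions under $F$. In the second part, this growth is turned into a count of holomorphic functions. As applications, we show that a polynomial automorphism which is the time-one map of a holomorphic flow has dynamical degree $1$, and that having dynamical degree $1$ is invariant under holomorphic conjugacy.
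\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

It is a classical problem to decide which algebraic features of a polynomial automorphism $F$ of $\C^n$ are visible to complex analysis. The most basic of these features is the dynamical degree
$$
\lambda(F)=\lim_{k\to\infty}(\deg F^k)^{1/k}\geq 1 .
$$
Can an automorphism with $\lambda(F)>1$ be the time-one map of a holomorphic flow, whose other elements may be transcendental? Can a biholomorphism of $\C^n$ conjugate it to an affine map? For $n=2$, both answers are negative. Friedland and Milnor \cite{FM} showed that such an $F$ is conjugate to a composition of H\'enon maps, and its topological entropy is $\log\lambda(F)$ by \cite{Sm}. The polynomial time-one maps of $\C^2$ and their flows were classified by Buzzard and Forn{\ae}ss \cite{BF} and by Ahern, Forstneri\v{c} and Varolin \cite{AF,AFV}. More recently, Cantat and Dujardin \cite{CD} proved that holomorphic conjugacies between plane automorphisms with $\lambda>1$ are polynomial. For $n\geq3$ there is no analogue of the theorem of Friedland and Milnor. Moreover, an automorphism with $\lambda(F)>1$ can be smoothly conjugate to a translation (Example~\ref{ex:henon}), so periodic points and topological entropy are of no help. As far as we know, both questions were open for every $n\geq 3$.

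These questions are tied to Serre's problem \cite{Se}, which asks whether a holomorphic bundle with Stein base and Stein fibre is Stein. After the first counterexample of Skoda \cite{Sk}, Demailly \cite{De78} found counterexamples over annuli whose monodromy is an explicit polynomial automorphism of $\C^2$; see also Rosay \cite{Ro}. For Reinhardt fibres with monomial monodromy, C{\oe}ur\'e and L{\oe}b \cite{CL} gave a counterexample, and Oeljeklaus and Zaffran \cite{OZ,Za} showed that the answer depends on the modulus of the annulus and on a spectral radius. All these arguments use the explicit form of the monodromy. Here we treat an arbitrary polynomial automorphism.

Let $\cA=\{r<|x|<R\}$ be an annulus, with $0\leq r<R\leq\infty$, and let $E(\cA,F)$ be the flat $\C^n$-bundle over $\cA$ with monodromy $F$. We set
$$
\ell(\cA)=\frac{2\pi^2}{\log(R/r)}\in[0,\infty),\qquad \Lambda(F)=\max\big(\lambda(F),\lambda(F^{-1})\big).
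$$
When it is positive, $\ell(\cA)$ is the hyperbolic length of the closed geodesic of $\cA$. Our main result combines Theorem~\ref{theo:main} and Proposition~\ref{propo:suff}.

\begin{theointro}
Let $F$ be a polynomial automorphism of $\C^n$, $n\geq2$.
\begin{itemize}
\item If $E(\cA,F)$ is Stein, then $\log\Lambda(F)\leq(n-1)\ell(\cA)$.
\item If $\log\Lambda(F)\leq\ell(\cA)$, then $E(\cA,F)$ is Stein.
\end{itemize}
In particular, $E(\C^\times,F)$ is Stein if and only if $\lambda(F)=1$.
\end{theointro}

The substance lies in the first assertion. It says that \emph{every} polynomial automorphism with $\lambda(F)>1$ is the monodromy of a counterexample to Serre's problem over all sufficiently thick annuli. The two assertions give an exact criterion when $\ell(\cA)=0$ or $n=2$. For $n\geq3$, we do not decide the range $\ell(\cA)<\log\Lambda(F)\leq(n-1)\ell(\cA)$. This range plays no role in the two opening questions, which we answer in every dimension; see Corollaries~\ref{coro:flow} and~\ref{coro:conj}.

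\begin{theointro}
Let $F$ and $F'$ be polynomial automorphisms of $\C^n$, $n\geq 2$.
\begin{itemize}
\item If $F$ is the time-one map of a real or complex one-parameter group of holomorphic automorphisms of $\C^n$, then $\lambda(F)=1$.
\item If $F$ and $F'$ are conjugate by a biholomorphism of $\C^n$, then $\Lambda(F)\leq\Lambda(F')^{n-1}$. Hence $\lambda(F)=1$ if and only if $\lambda(F')=1$.
\end{itemize}
\end{theointro}

$$\ast\ast\ast$$

In the first part, we assume that $\lambda(F)>1$ and build the tool on which the proof rests. It is a non-constant plurisubharmonic function $G\geq0$ with $G\circ F=\lambda(F)G$, which grows more slowly than $(\log|z|)^\gamma$ for every $\gamma>1$. This control of the growth is essential for us. Green functions are classical for algebraically stable maps \cite{Si} and in dimension two \cite{FJ}, but we cannot rely on a good compactification. We start instead from a dichotomy for the degrees of $P\circ F^m$ and $P\circ F^{-m}$, valid for all polynomials $P$. Like the recursive inequalities of Xie \cite{Xie}, of which it is a counterpart for hypersurfaces, it comes from a gap between successive ratios of dynamical degrees. Section~\ref{sec:reminders} gathers the background. The dichotomy is proved in Section~\ref{sec:dicho}, and $G$ is constructed in Section~\ref{sec:green}.

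$$\ast\ast\ast$$

In the second part, we assume that $E(\cA,F)$ is Stein and put $\theta=e^{-m\ell(\cA)}$. We obtain large bounded pseudoconvex sets in $\C^n$ which $F^{-m}$ maps into themselves once they have been shrunk, in a logarithmic sense, by the factor $\theta$. We cut such a set with a sublevel set of $G$ and count the holomorphic functions of a given growth on it. Shrinking multiplies the count by at most about $\theta^{-n}$. On the other hand, $G$ is so small on the image under $F^{-m}$ that the count is multiplied by nearly $\lambda(F)^m/\theta$. Comparing the two factors gives the theorem. Section~\ref{sec:bundles} introduces the bundles and contains the sufficient condition. The necessary condition is the object of Section~\ref{sec:main}, and Section~\ref{sec:appli} is devoted to applications and examples.

\vskip5pt
\noindent{\bf General conventions.} Throughout, $n\geq2$, $F$ is a polynomial automorphism of $\C^n$ and $\lambda=\lambda(F)$. We write psh for plurisubharmonic, and $\|f\|_Y$ for the supremum of $|f|$ on $Y$. Euclidean balls are indexed by the \emph{logarithm} of their radius: $B(t)=\{z\in\C^n : |z|\leq e^t\}$.

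\part{Growth of plurisubharmonic functions under a polynomial automorphism}

\section{Degrees and plurisubharmonic functions}\label{sec:reminders}

\subsection{Dynamical degrees}
For $0\leq j\leq n$, let $d_j(F)$ be the number of points of $F^{-1}(L)\cap L'$, where $L$ and $L'$ are generic affine subspaces of codimension $j$ and of dimension $j$ respectively. We have $d_0=d_n=1$, $d_1(F)=\deg F$ and $d_j(F^{-1})=d_{n-j}(F)$. The limits $\lambda_j=\lim_k d_j(F^k)^{1/k}$ exist and form a log-concave sequence; see \cite{RS,DS}. So the numbers $\mu_j=\lambda_j/\lambda_{j-1}$ satisfy
$$
\lambda=\mu_1\geq\mu_2\geq\dots\geq\mu_n,\qquad \mu_1\cdots\mu_n=1,
$$
and the corresponding numbers for $F^{-1}$ are their inverses. In particular $\lambda(F^{-1})=\lambda_{n-1}\leq\lambda^{n-1}$, so that $\lambda=1$ if and only if $\Lambda(F)=1$.

If $\lambda>1$, there is a unique $p<n$ such that $\mu_1=\dots=\mu_p>\mu_{p+1}$. We then set
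$$
\mu=\max(1,\mu_{p+1})<\lambda .
$$

\subsection{Volumes of spaces of polynomials}
If $V,W$ are finite dimensional subspaces of $\C[z]=\C[z_1,\dots,z_n]$ containing $1$, we denote by $VW$ the span of the products of their elements, and we set
$$
\vol(V)=\lim_{k\to\infty}n!\,k^{-n}\dim V^k .
$$
We recall two facts from \cite{KK}. The number $[V_1,\dots,V_n]$ of common zeros in $\C^n$ of generic elements of $V_1,\dots,V_n$ is symmetric, and additive in each argument with respect to the product of subspaces. If $V$ generates the field $\C(z)$, then $\vol(V)=[V,\dots,V]$.

For $k\in\Z$ and an integer $a\geq1$, let $\cP_k(a)=\{P\circ F^k : \deg P\leq a\}$. The two facts give
\begin{equation}\label{eq:volP}
\vol\big(\cP_0(a)\Span(1,P)\big)\geq a^{n-1}\deg P
\end{equation}
and $\vol(\cP_i(a)\cP_{i+k}(b))=\sum_j\binom nj d_j(F^k)a^{n-j}b^j$. Comparing this sum with its largest term, we get
\begin{equation}\label{eq:vol}
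\vol\big(\cP_i(a)\cP_{i+k}(b)\big)=e^{o(|k|)}\prod_{j=1}^n\max(a,\mu_j^kb)\qquad(|k|\to\infty),
\end{equation}
uniformly in $i,a,b$. Finally, Lemma~\ref{lem:ruzsa}, applied to the powers of three subspaces $V,W,W'$, yields
\begin{equation}\label{eq:ruzsa}
\vol(V)\vol(WW')\leq\vol(VW)\vol(VW').
\end{equation}

\subsection{Plurisubharmonic functions}
The standard facts used below can be found in \cite{Ho1,Ho2}. Let $v\not\equiv-\infty$ be psh near $B(t)$. We denote by $M(v,t)$ its maximum on $B(t)$ and by $S(v,t)$ its mean on $\partial B(t)$. Both are convex and non-decreasing in $t$.

The Poisson kernel of $B(t)$, relative to the normalized measure of the sphere, is at least $1/\kappa$ on $B(t-1)$, for some $\kappa\geq1$ depending only on $n$. Applying this to the non-negative superharmonic function $M(v,t)-v$, we get $M(v,t)-S(v,t)\leq\kappa(M(v,t)-M(v,t-1))$. By convexity, if $v$ is psh near $B(t')$ and $t'>t$, then
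\begin{equation}\label{eq:poisson}
M(v,t)-S(v,t)\leq\kappa\,\frac{M(v,t')-M(v,t)}{t'-t}.
\end{equation}

We will use the Ohsawa--Takegoshi theorem \cite{OT} in the following form. If $v$ is psh on an open ball of radius $R$ and $z_0$ is a point of this ball, there is a holomorphic function $f$ on the ball such that
\begin{equation}\label{eq:OT}
f(z_0)=e^{v(z_0)},\qquad \int|f|^2e^{-2v}\leq C_nR^{2n},
\end{equation}
where $C_n$ depends only on $n$.

Let $\varphi=\max(1,\log|z_1|,\dots,\log|z_n|)$. For every $s>\lambda$, there is a constant $C$ such that
\begin{equation}\label{eq:upper}
\varphi\circ F^k\leq Cs^k\varphi\qquad(k\geq0).
\end{equation}
Indeed, it suffices to choose $l\geq 1$ with $\deg F^l\leq s^l$ and to iterate an inequality $\varphi\circ F^l\leq s^l\varphi+c$.

\section{A dichotomy}\label{sec:dicho}

In this section, we assume that $\lambda>1$ and we fix real numbers $\alpha,\beta$ such that $\mu<\alpha<\beta<\lambda$.

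\subsection{Polynomials}

\begin{propo}\label{propo:dicho}
If $m$ is large enough, every non-zero polynomial $P$ satisfies
$$
\deg P\leq\max\big(\beta^{-m}\deg(P\circ F^m),\ \alpha^m\deg(P\circ F^{-m})\big).
$$
\end{propo}

\begin{proof}
Assume that $P$ violates the inequality for some $m$, and let $D=\deg P$. The powers of $P$ violate it too, so we may take $D$ as large as we wish. We set $\delta=\max(\beta/\lambda,\mu/\alpha)^m$ and
$$
a=\lceil\alpha^{-m}D\rceil,\qquad b=\lceil\beta^mD\rceil,\qquad c=\lceil\delta D\rceil,
$$
with $D$ so large that rounding up changes these numbers by a factor of at most $2$. Then $P$ belongs to $W=\cP_m(a)$ and to $W'=\cP_{-m}(b)$. Hence $V=\cP_0(c)\Span(1,P)$ satisfies $VW\subset\cP_0(c)\cP_m(2a)$ and $VW'\subset\cP_0(c)\cP_{-m}(2b)$.

Let $x_j=(\mu_j/\alpha)^m$ and $y_j=(\beta/\mu_j)^m$. By \eqref{eq:vol} and $\mu_1\cdots\mu_n=1$, we have, uniformly in $P$,
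\begin{align*}
\vol(VW)&\leq e^{o(m)}D^n\textstyle\prod_j\max(\delta,x_j),\\
\vol(VW')&\leq e^{o(m)}D^n\textstyle\prod_j\max(\delta,y_j),\\
\vol(WW')&= e^{o(m)}D^n\textstyle\prod_j\max(x_j,y_j).
\end{align*}
For $j\leq p$ we have $x_j\geq1$ and $y_j\leq\delta$. For $j>p$ we have $x_j\leq\delta$ and $y_j\geq1$. In both cases, $\max(\delta,x_j)\max(\delta,y_j)=\delta\max(x_j,y_j)$. So \eqref{eq:ruzsa} gives $\vol(V)\leq e^{o(m)}\delta^nD^n$, whereas $\vol(V)\geq\delta^{n-1}D^n$ by \eqref{eq:volP}. As $\delta$ decreases exponentially with $m$, this is impossible for large $m$.
\end{proof}

From now on in this section, $m$ is an integer for which Proposition~\ref{propo:dicho} holds.

\begin{lem}\label{lem:norms}
For every $D$, there is a constant $C$ such that, for all $t\geq0$ and all polynomials $P$ of degree at most $D$,
$$
\|P\|_{B(t)}\leq C\max\big(\|P\circ F^m\|_{B(\beta^{-m}t)},\ \|P\circ F^{-m}\|_{B(\alpha^mt)}\big).
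$$
\end{lem}

\begin{proof}
The functions $P\mapsto\deg(P\circ F^{\pm m})$ define two filtrations of $\cP_0(D)$. Let $(e_i)$ be a basis adapted to both, let $d_i^\pm=\deg(e_i\circ F^{\pm m})$, and write $P=\sum c_i(P)e_i$. The linear form $c_i$ vanishes when $\deg(P\circ F^{\pm m})<d_i^\pm$. It is therefore a linear combination of the Taylor coefficients of $P\circ F^{\pm m}$ of degree at least $d_i^\pm$. Cauchy's estimates give
$$
|c_i(P)|\leq C'e^{-xd_i^\pm}\|P\circ F^{\pm m}\|_{B(x)}\qquad(x\geq0).
$$
Moreover $\|e_i\|_{B(t)}\leq C'e^{t\deg e_i}$, and $\deg e_i\leq\max(\beta^{-m}d_i^+,\alpha^md_i^-)$ by Proposition~\ref{propo:dicho}. So each term $c_i(P)e_i$ obeys the required bound.
\end{proof}

\subsection{Plurisubharmonic functions}
The constant in Lemma~\ref{lem:norms} depends on the degree. We remove this dependence by approximating psh functions with holomorphic ones, as in \cite{De92}. Let $T=4\alpha^m\max(\deg F^m,\deg F^{-m})$.

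\begin{propo}\label{propo:dichopsh}
For every $\eta>0$, there exists $t_0$ such that, for all $t\geq t_0$ and all psh functions $v\geq0$ on $\C^n$,
$$
M(v,t)\leq\max\big(M(v\circ F^m,2\beta^{-m}t),\ M(v\circ F^{-m},2\alpha^mt)\big)+\eta M(v,Tt).
$$
\end{propo}

\begin{proof}
In this proof, the constants and the lower bounds imposed on $t$ do not depend on $v$. For large $t$, the ball $B(Tt/2)$ contains $B(t)$, $F^m(B(\beta^{-m}t+1))$ and $F^{-m}(B(\alpha^mt+1))$. The inequality is homogeneous in $v$, and trivial if $M(v,Tt)=0$. So we may assume that $M(v,Tt)=Nt$, where $N=2nT/\eta$. Let $y\geq0$ be the maximum which appears on the right-hand side.

Choose $z_0\in B(t)$ with $v(z_0)=M(v,t)$, and let $f$ be given by \eqref{eq:OT} on the interior of $B(Tt)$. The mean value inequality on balls of radius $1$ gives
$$
\|f\|_{B(Tt-1)}\leq Ce^{(N+nT)t}.
$$
The Jacobian of $F$ is constant, so the same argument applied to $f\circ F^{\pm m}$ gives
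$$
\|f\circ F^m\|_{B(\beta^{-m}t)}\leq Ce^{y+nTt},\qquad\|f\circ F^{-m}\|_{B(\alpha^mt)}\leq Ce^{y+nTt}.
$$
Fix an integer $D\geq4(N+nT)/T$, and let $P$ be the Taylor polynomial of $f$ of order $D$ at $0$. On $B(Tt/2)$ we have, for large $t$,
$$
|f-P|\leq Ce^{(N+nT)t}\sum_{k>D}e^{-k(Tt/2-1)}\leq1 .
$$
Lemma~\ref{lem:norms} now gives $e^{M(v,t)}=|f(z_0)|\leq1+\|P\|_{B(t)}\leq C'e^{y+nTt}$. For large $t$, it follows that $M(v,t)\leq y+2nTt=y+\eta M(v,Tt)$.
\end{proof}

\section{Green functions of controlled growth}\label{sec:green}

We still assume that $\lambda>1$.

\begin{propo}\label{propo:green}
There is a non-constant psh function $G\geq0$ on $\C^n$ such that $G\circ F=\lambda G$ and $M(G,t)=O(t^\gamma)$ as $t\to\infty$, for every $\gamma>1$. Moreover, there are functions $G_j\geq0$, $j\geq1$, with the following properties:
\begin{enumerate}
\item each $G_j$ is the maximum of finitely many functions $c\log|P|$, with $c>0$ and $P\in\C[z]$;
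\item $M(G_j,t)\to M(G,t)$ for every $t$;
\item for every $m\geq1$, we have $G_j\circ F^{-m}\leq\lambda^{-m}G_j+o(1)$ as $j\to\infty$, uniformly on bounded sets.
\end{enumerate}
\end{propo}

The proof rests on the next lemma, which bounds an approximate eigenfunction on all balls in terms of its size on one fixed ball.

\begin{lem}\label{lem:descent}
Let $1\leq\gamma_1\leq\gamma_2$, $0<a<\lambda^{\gamma_1}$ and $b>\mu^{\gamma_2}$. There are constants $t_0,C\geq1$ with the following property. If $v\geq0$ is psh on $\C^n$ and
$$
v\circ F\leq av,\qquad v\circ F^{-1}\leq b^{-1}v+\varphi\circ F^{-1},\qquad M(v,t)=o(t^{\gamma_2}),
$$
then $M(v,t)\leq C(1+M(v,t_0))\,t^{\gamma_1}$ for all $t\geq1$.
\end{lem}

\begin{proof}
Choose $\mu<\alpha<\beta<\lambda$ with $\alpha^{\gamma_2}<b$ and $a<\beta^{\gamma_1}$. Choose $m$ so large that Proposition~\ref{propo:dicho} holds and
$$
2\beta^{-m}\leq1,\qquad a^m(2\beta^{-m})^{\gamma_1}\leq\tfrac12,\qquad b^{-m}(2\alpha^m)^{\gamma_2}\leq\tfrac12 .
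$$
Let $t_0\geq\beta^m$ be given by Proposition~\ref{propo:dichopsh} for $\eta=T^{-\gamma_2}/4$. Iterating the hypotheses, we find $v\circ F^m\leq a^mv$ and $v\circ F^{-m}\leq b^{-m}v+C_1\varphi$, where $C_1$ does not depend on $v$.

For $\varepsilon>0$, let $h(t)=t^{\gamma_1}+\varepsilon t^{\gamma_2}$. We have $h(xt)\leq x^{\gamma_1}h(t)$ for $x\leq1$ and $h(xt)\leq x^{\gamma_2}h(t)$ for $x\geq1$. The function $M(v,\cdot)/h$ tends to $0$ at infinity, so it reaches its maximum $A$ on $[1,\infty)$ at some point $t$. If $t\leq t_0$, then $A\leq M(v,t_0)$. If $t>t_0$, Proposition~\ref{propo:dichopsh} gives
\begin{align*}
Ah(t)&\leq\max\big(a^mAh(2\beta^{-m}t),\ b^{-m}Ah(2\alpha^mt)+2C_1\alpha^mt\big)+\eta Ah(Tt)\\
&\leq\tfrac34Ah(t)+2C_1\alpha^mt .
\end{align*}
Since $h(t)\geq t$, we get $A\leq8C_1\alpha^m$. Neither bound depends on $\varepsilon$, and we let $\varepsilon$ tend to $0$.
\end{proof}

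\begin{proof}[Proof of Proposition~\ref{propo:green}]
Choose $1<\gamma_1<\gamma_2$ and $b<\lambda<a$ such that $\mu^{\gamma_2}<b$ and $a<\lambda^{\gamma_1}$. Let $t_0$ and $C$ be given by Lemma~\ref{lem:descent}. For $b\leq\nu<\lambda<s\leq a$ and an integer $l\geq0$, consider
$$
v=\sup_{k\geq0}\,c_k\,\varphi\circ F^k,\qquad c_k=\begin{cases}\nu^{-k}&\text{if }k\leq l,\\ \nu^{-l}s^{l-k}&\text{if }k\geq l.\end{cases}
$$
By \eqref{eq:upper}, applied with a number between $\lambda$ and $s$, all but finitely many terms are smaller than the first one. So $v$ is a finite maximum as in (1), and $M(v,t)=O(t)$. As $\nu\leq c_k/c_{k+1}\leq s$, we have
\begin{equation}\label{eq:quasi}
v\circ F\leq sv,\qquad v\circ F^{-1}\leq\nu^{-1}v+\varphi\circ F^{-1}.
\end{equation}
Lemma~\ref{lem:descent} gives
\begin{equation}\label{eq:unif}
M(v,t)\leq C(1+M(v,t_0))\,t^{\gamma_1}\qquad(t\geq1).
\end{equation}

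We claim that, for fixed $\nu$ and $s$, the number $M(v,t_0)$ is unbounded as $l\to\infty$. Otherwise, by \eqref{eq:unif}, the upper semicontinuous regularization $v_\infty$ of $\sup_k\nu^{-k}\varphi\circ F^k$ is psh and satisfies $M(v_\infty,t)=O(t^{\gamma_1})$. It also satisfies \eqref{eq:quasi} with $s$ replaced by $\nu$. Since $\nu<\lambda$, Lemma~\ref{lem:descent} applies with the parameters $(1,\gamma_2,\nu,b)$, and gives $M(v_\infty,t)\leq C't$ for $t\geq1$. But $M(\varphi\circ F^k,t)/t$ tends to $\deg F^k$ as $t\to\infty$. So $\deg F^k\leq C'\nu^k$ for all $k$, which contradicts $\nu<\lambda$ and proves the claim.

We can therefore choose $\nu_j\to\lambda$, $s_j\to\lambda$ and $l_j$ such that the corresponding functions $v_j$ satisfy $M(v_j,t_0)\to\infty$. We set $G_j=v_j/M(v_j,t_0)$. By \eqref{eq:unif}, these functions are locally uniformly bounded, and (3) follows from \eqref{eq:quasi}. After extraction, they converge in $L^1_{\rm loc}$ and almost everywhere to a psh function $G\geq0$. Hartogs' lemma gives $\limsup_j M(G_j,t)\leq M(G,t)$. The mean value inequality gives $M(G,t')\leq\liminf_jM(G_j,t)$ for $t'<t$. As $M(G,\cdot)$ is continuous, (2) follows. In particular, $M(G,t_0)=1$ and $M(G,t)=O(t^{\gamma_1})$.

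By \eqref{eq:quasi}, the psh functions $G\circ F$ and $\lambda G$ agree almost everywhere, hence everywhere. Since $G\neq0$ and $\lambda>1$, the function $G$ is not constant. Finally, for $1<\gamma\leq\gamma_1$, Lemma~\ref{lem:descent} with the parameters $(\gamma,\gamma_2,\lambda,b)$ gives $M(G,t)=O(t^\gamma)$.
\end{proof}

\part{The Serre problem for polynomial monodromy}

\section{Flat bundles over annuli}\label{sec:bundles}

Let $\cA$ be an annulus, with universal cover $\widetilde{\cA}$, and let $\sigma$ generate the deck group. We denote by $E(\cA,F)$ the quotient of $\widetilde{\cA}\times\C^n$ by $(\zeta,z)\mapsto(\sigma\zeta,F(z))$. The choice of $\sigma$ does not affect our statements, which are symmetric in $F$ and $F^{-1}$. If $\ell=\ell(\cA)$ is positive, we may take
$$
\widetilde{\cA}=\HH=\{\operatorname{Re}\zeta>0\},\qquad\sigma\zeta=e^{-\ell}\zeta .
$$
Recall that a complex manifold is Stein if and only if it carries a smooth strictly psh exhaustion function \cite{Ho1}.

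The sufficient condition comes from a Poincar\'e series with doubly exponential weights, of the kind used for monomial monodromy in \cite{OZ,Za}.

\begin{propo}\label{propo:suff}
If $\log\Lambda(F)\leq\ell(\cA)$, then $E(\cA,F)$ is Stein.
\end{propo}

\begin{proof}
Let $\ell=\ell(\cA)$, and let $\psi$ be a smooth, radial, strictly subharmonic exhaustion function of $\cA$. Assume first that $\log\Lambda(F)<\ell$. We set $\chi(\zeta)=\exp(-\zeta-1/\zeta)$ and
$$
u(\zeta,z)=\psi+\sum_{k\in\Z}|\chi(e^{-k\ell}\zeta)|^2\,|F^k(z)|^2\qquad((\zeta,z)\in\HH\times\C^n).
$$
On a compact subset of $\HH$, we have $|\chi(e^{-k\ell}\zeta)|\leq\exp(-ce^{|k|\ell})$ for some $c>0$. By \eqref{eq:upper} for $F$ and $F^{-1}$, the series converges locally uniformly, and so do its derivatives by Cauchy's estimates. Thus $u$ is a smooth function on $E(\cA,F)$. It is the sum of $\psi+|\chi(\zeta)z|^2$ and of a non-negative psh function, so it is a strictly psh exhaustion function.

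In general, the non-empty sets $\cA_c=\{\psi<c\}$ are annuli with $\ell(\cA_c)>\ell$. So the manifolds $E(\cA_c,F)$ are Stein. Each of them is a sublevel set of a psh function in the larger ones, hence is Runge in them. An increasing union of Stein manifolds, each Runge in the next, is Stein \cite{St}.
\end{proof}

\section{Stein bundles have small dynamical degree}\label{sec:main}

\begin{theo}\label{theo:main}
If $E(\cA,F)$ is Stein, then $\log\Lambda(F)\leq(n-1)\ell(\cA)$.
\end{theo}

We need two lemmas. The first one is the only place where the Stein hypothesis is used. Like the arguments of \cite{Sk,De78}, it compares the size of a psh function on different fibres.

\begin{lem}\label{lem:hartogs}
Assume that $\ell=\ell(\cA)>0$ and that $E(\cA,F)$ is Stein. Let $m\geq1$ and $\theta=e^{-m\ell}$, and let $Y\subset\C^n$ be compact. There exist a bounded pseudoconvex open set $U\supset Y$ and a continuous psh exhaustion function $\omega\geq0$ of $U$ such that
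$$
\omega\leq\theta/6\ \text{ on }Y,\qquad F^{-m}\big(\{\omega<\theta/3\}\big)\subset\{\omega\leq1/2\}.
$$
\end{lem}

\begin{proof}
Let $u$ be the lift to $\HH\times\C^n$ of a smooth strictly psh exhaustion function. It satisfies $u(\zeta,F^{-m}(z))=u(\theta\zeta,z)$. Choose $L$ larger than the maximum of $u$ on $\{|\zeta-1|\leq e^{-\theta/6}\}\times Y$. The open set $U=\{z : u(1,z)<L\}$ is bounded and pseudoconvex. For $z\in U$, let
$$
R(z)=\sup\{R\in(0,1) : u(\zeta,z)<L\text{ whenever }|\zeta-1|\leq R\},
$$
and let $\omega=-\log R$. This function is psh, because $R$ is the Hartogs radius of the pseudoconvex open set $\{|\zeta-1|<1,\ u<L\}$. It is at most $\theta/6$ on $Y$.

The functions $u(\cdot,z)$ are strictly subharmonic. By the maximum principle, for $c>0$,
$$
\{\omega\leq c\}=\{z\in\C^n : u(\zeta,z)\leq L\text{ whenever }|\zeta-1|\leq e^{-c}\}.
$$
These sets are compact, so $\omega$ is a continuous exhaustion function.

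Finally, let $\omega(z)<\theta/3$, so that $R(z)>1-\theta/3$. If $|\zeta-1|\leq2/3$, then $|\theta\zeta-1|\leq1-\theta/3$, and hence $u(\zeta,F^{-m}(z))=u(\theta\zeta,z)<L$. So $F^{-m}(z)\in U$ and $\omega(F^{-m}(z))\leq\log(3/2)<1/2$.
\end{proof}

The second lemma says that the powers of a rapidly growing polynomial are linearly independent, in a quantitative way, over slowly growing functions. We write $|f|_t=\|f\|_{B(t)}$ and $[f]_t=\exp S(\log|f|,t)$. The quantity $[f]_t$ is multiplicative in $f$, non-decreasing in $t$, and at most $|f|_t$. The constant $\kappa$ is that of \eqref{eq:poisson}.

\begin{lem}\label{lem:indep}
Let $J\geq1$ be an integer, and let $t\geq100\kappa J$ and $N\geq10$. Let $Q$ be a polynomial such that
$$
|Q|_1\leq e^{N/10},\qquad|Q|_t=e^N,\qquad|Q|_{2t}\leq e^{8N}.
$$
Let $f_0,\dots,f_{J-1}$ be holomorphic near $B(2t)$, with $|f_j|_{2t}\leq e^{N/4}|f_j|_0$ for all $j$ and $\max_j|f_j|_0=1$. Then $g=\sum_jf_jQ^j$ satisfies
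$$
|g|_t\geq e^{-JN},\qquad|g|_{2t}\leq e^{9JN}.
$$
\end{lem}

\begin{proof}
By \eqref{eq:poisson}, we have $\log[Q]_t\geq N-7\kappa N/t\geq 9N/10$. Let $f$ be one of the $f_j$ and let $h$ be holomorphic near $B(t)$. We claim that
\begin{equation}\label{eq:nondiv}
|f|_0\leq2|f+Qh|_t .
\end{equation}
If not, then $|Qh|_0\geq|f|_0/2>0$ and $|Qh|_t\leq2e^{N/4}|f|_0$. So $v=\log|Qh|$ satisfies $M(v,t)-M(v,1)\leq N/4+\log4\leq N/2$. By \eqref{eq:poisson},
$$
S(v,t)-S(v,1)\leq\frac N2\Big(1+\frac\kappa{t-1}\Big)<\frac{4N}5 .
$$
But $S(v,t)-S(v,1)\geq\log[Q]_t-\log[Q]_1\geq4N/5$. This contradiction proves \eqref{eq:nondiv}.

Define $g_J=0$ and $g_j=f_j+Qg_{j+1}$, so that $g_0=g$. We have $|g_j|_{2t}\leq Je^{N/4+8N(J-1)}\leq e^{9JN}$, which proves the second inequality of the lemma. By \eqref{eq:nondiv}, we have $|f_j|_0\leq2|g_j|_t$. Hence
$$
[g_{j+1}]_t\leq\frac{|g_j-f_j|_t}{[Q]_t}\leq(1+2e^{N/4})e^{-9N/10}|g_j|_t\leq|g_j|_t .
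$$
Let $x_j=9JN-\log|g_j|_t\in[0,\infty]$. If $x_{j+1}$ is finite, \eqref{eq:poisson} gives
$$
\log[g_{j+1}]_t\geq\log|g_{j+1}|_t-\kappa x_{j+1}/t,
$$
and therefore $x_j\leq(1+\kappa/t)x_{j+1}$. Choose $i$ with $|f_i|_0=1$. Then $x_i\leq9JN+\log2$, so that $x_0\leq e^{1/100}(9JN+\log2)\leq10JN$. This is the first inequality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:main}]
The part of a Stein bundle lying over a smaller annulus is Stein. So the case $\ell(\cA)=0$ follows from the others, and we assume that $\ell=\ell(\cA)>0$. The map $\zeta\mapsto1/\zeta$ induces a biholomorphism between $E(\cA,F)$ and $E(\cA,F^{-1})$. It is therefore enough to prove that $\log\lambda\leq(n-1)\ell$, and we may assume that $\lambda>1$. Let $G$ and $G_j$ be given by Proposition~\ref{propo:green}.

\vskip3pt
\noindent\emph{Step 1: choice of the sets.} Fix $\gamma\in(1,2)$ and an integer $m$, and set
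$$
\theta=e^{-m\ell},\qquad s=\lambda^m/\theta,\qquad J=\lfloor(s/4)^{1/\gamma}\rfloor .
$$
We take $m$ so large that $J\geq2$. We are going to prove that
\begin{equation}\label{eq:goal}
J\leq(3000/\theta)^n .
\end{equation}
Letting $m\to\infty$, this gives $(\log\lambda+\ell)/\gamma\leq n\ell$. The theorem follows by letting $\gamma\to1$.

The set $F^{-m}(B(0))$ contains a ball $z_*+B(-c)$, with $c>0$. The function $M(G,t)$ tends to infinity, while $M(G,t)/t^\gamma$ tends to $0$. By maximizing the latter on a half-line, we find arbitrarily large $t$ such that
$$
M(G,xt)\leq x^\gamma M(G,t)\qquad\text{for all }x\geq1 .
$$
We fix such a $t$, with moreover
$$
t\geq100\kappa J,\qquad t\geq c+5,\qquad |z_*|\leq e^t,\qquad M(G,1)\leq M(G,t)/20 .
$$
Let $U$ and $\omega$ be given by Lemma~\ref{lem:hartogs} for $Y=B(Jt)$. By Proposition~\ref{propo:green}, for $j$ large, the function $H=G_j/M(G_j,t)$ satisfies
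$$
M(H,1)\leq\tfrac1{10},\quad M(H,t)=1,\quad M(H,2t)\leq8,\quad M(H,Jt)\leq2J^\gamma\leq\tfrac s2,
$$
as well as $H\circ F^{-m}\leq\lambda^{-m}H+1$ on $U$. We fix such a $j$. Then $w=\max(\omega,H/s)$ is a continuous psh exhaustion function of $U$. We set
$$
X=\{w\leq1/2\},\qquad U'=\{w<\theta/3\}.
$$
On $U'$, we have $\omega\circ F^{-m}\leq1/2$ and $H\circ F^{-m}\leq\lambda^{-m}\theta s/3+1\leq2\leq s/2$. Altogether,
\begin{equation}\label{eq:sets}
B(0)\subset\{w\leq\theta/6\},\qquad B(Jt)\subset X,\qquad F^{-m}(U')\subset X\cap\{H\leq2\}.
\end{equation}

\vskip3pt
\noindent\emph{Step 2: a counting function.} For $\tau>0$, let $\Delta(\tau)$ be the largest dimension of a subspace $W\subset\cO(U)$ whose non-zero elements all satisfy
$$
0<\|f\|_X\leq e^\tau|f|_0 .
$$
Such counts are familiar from the theory of widths of spaces of holomorphic functions, see for instance \cite{Ni}, but we only need an elementary bound. By Schwarz's lemma and the inclusion $B(1)\subset X$, a non-zero $f\in W$ vanishes at $0$ to order at most $\tau$. Since the constants form an admissible space,
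\begin{equation}\label{eq:poly}
1\leq\Delta(\tau)\leq(1+\tau)^n .
\end{equation}
We will show that, for all sufficiently large $\tau$,
\begin{equation}\label{eq:rec}
\Delta(3000\,\tau/\theta)\geq J\Delta(\tau).
\end{equation}
Iterating \eqref{eq:rec} and comparing with \eqref{eq:poly} gives \eqref{eq:goal}.

\vskip3pt
\noindent\emph{Step 3: multiplying the dimension by $J$.} Let $\tau$ be large and let $W$ be as in Step 2, of dimension $\Delta(\tau)$. As $B(Jt)\subset X$, convexity gives $|f|_{2t}\leq e^{2\tau/J}|f|_0$ for $f\in W$. By Proposition~\ref{propo:green}(1), there are $c'>0$ and a polynomial $P$ such that $c'\log|P|\leq H$ and $c'\log|P|_t=1$. Since $\tau$ is large, we can choose an integer $l$ such that $N=l/c'$ satisfies
$$
10\leq8\tau/J\leq N\leq9\tau/J .
$$
The polynomial $Q=P^l$ satisfies $\log|Q|\leq NH$ and $|Q|_t=e^N$. It therefore meets the hypotheses of Lemma~\ref{lem:indep}.

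Let $f_0,\dots,f_{J-1}\in W$ with $\max_i|f_i|_0=1$, and let $g=\sum_if_iQ^i$. Lemma~\ref{lem:indep} gives $|g|_t\geq e^{-9\tau}$ and $|g|_{2t}\leq e^{81\tau}$. Consider the concave function
$$
y(x)=81\tau-\log\|g\|_{z_*+B(x)}\qquad(x\leq2t-1).
$$
We have $B(t)\subset z_*+B(t+1)$ and $z_*+B(2t-1)\subset B(2t)$, so $y(t+1)\leq90\tau$ and $y(2t-1)\geq0$. By concavity,
$$
y(-c)\leq\frac{2t-1+c}{t-2}\,y(t+1)\leq270\tau .
$$
Hence $|g\circ F^{-m}|_0\geq e^{-189\tau}$. On the other hand, \eqref{eq:sets} gives
$$
\|g\circ F^{-m}\|_{U'}\leq Je^{\tau+2JN}\leq e^{20\tau}.
$$
By homogeneity, the linear map $(f_i)\mapsto(\sum_if_iQ^i)\circ F^{-m}$ from $W^{\oplus J}$ to $\cO(U')$ is injective. Its image $W'$ has dimension $d=J\Delta(\tau)$, and
\begin{equation}\label{eq:Wprime}
\|h\|_{U'}\leq e^{209\tau}|h|_0\qquad(h\in W').
\end{equation}

\vskip3pt
\noindent\emph{Step 4: returning to $U$.} By Auerbach's lemma, the normed space $(W',\|\cdot\|_{U'})$ has a basis of unit vectors whose coordinate forms have norm $1$. We apply Lemma~\ref{lem:approx} to these vectors, with $k=\lceil2520\tau/\theta\rceil$, and extend by linearity. Using \eqref{eq:sets} and \eqref{eq:Wprime}, we obtain a linear map $h\mapsto\tilde h$ from $W'$ to $\cO(U)$ such that
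$$
|h-\tilde h|_0\leq Cd\,e^{-210\tau+209\tau}|h|_0,\qquad\|\tilde h\|_X\leq Cd\,e^{k+209\tau}|h|_0 ,
$$
where $C$ does not depend on $\tau$. By \eqref{eq:poly}, $d$ grows at most polynomially with $\tau$. So, for large $\tau$ and $h\neq0$, we have $|\tilde h|_0\geq|h|_0/2>0$ and $\|\tilde h\|_X\leq e^{3000\tau/\theta}|\tilde h|_0$. This proves \eqref{eq:rec}, and with it the theorem.
\end{proof}

\section{Applications}\label{sec:appli}

\subsection{Criteria for flat bundles}
Theorem~\ref{theo:main} and Proposition~\ref{propo:suff} immediately give the following.

\begin{coro}\label{coro:cstar}
Let $\cA$ be $\C^\times$ or a punctured disc. Then $E(\cA,F)$ is Stein if and only if $\lambda(F)=1$.
\end{coro}

Let now $\Sigma$ be any Riemann surface. For $g\in\pi_1(\Sigma)$, let $\ell(g)$ be the translation length of $g$ if $\Sigma$ is hyperbolic (with curvature $-1$), and $0$ otherwise.

\begin{coro}
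Let $\rho$ be a morphism from $\pi_1(\Sigma)$ to the group of polynomial automorphisms of $\C^n$. If the associated flat bundle over $\Sigma$ is Stein, then $\log\lambda(\rho(g))\leq(n-1)\ell(g)$ for all $g\in\pi_1(\Sigma)$.
\end{coro}

\begin{proof}
For $g\neq1$, the quotient of the universal cover of $\Sigma$ by $g$ is an annulus $\cA$ with $\ell(\cA)=\ell(g)$. The manifold $E(\cA,\rho(g))$ is a covering of the given bundle, so it is Stein \cite{St}. We apply Theorem~\ref{theo:main}.
\end{proof}

\subsection{Flows and conjugacies}

\begin{coro}\label{coro:flow}
We have $\lambda(F)=1$ in each of the following cases:
\begin{enumerate}
\item the difference equation $\Phi_{t+1}=F\circ\Phi_t$ has a solution consisting of automorphisms $\Phi_t$ of $\C^n$ which depend holomorphically on $t\in\C$;
\item $F=\Phi_1$ for a continuous one-parameter group $(\Phi_t)_{t\in\R}$ of holomorphic automorphisms of $\C^n$;
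\item $F$ belongs to a connected complex Lie group acting holomorphically on $\C^n$.
\end{enumerate}
\end{coro}

\begin{proof}
By Corollary~\ref{coro:cstar}, it suffices to show that $E(\C^\times,F)$ is holomorphically trivial. This bundle is the quotient of $\C\times\C^n$ by $(t,z)\mapsto(t+1,F(z))$. In case (1), the biholomorphism $(t,z)\mapsto(t,\Phi_t(z))$ conjugates $(t,z)\mapsto(t+1,z)$ to this map, and hence trivializes the bundle. In case (2), the action of $\R$ extends to a holomorphic action of $\C$ by a theorem of Forstneri\v{c} (see \cite{Fo} and \cite[\S1]{AFV}), and we are in case (1). In case (3), the bundle is associated with a principal bundle over $\C^\times$ with connected complex structure group. Such a bundle is trivial by Grauert's theorem \cite{Gr}.
\end{proof}

\begin{coro}\label{coro:conj}
If two polynomial automorphisms $F,F'$ of $\C^n$ are conjugate by a biholomorphism of $\C^n$, then $\Lambda(F)\leq\Lambda(F')^{n-1}$.
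\end{coro}

\begin{proof}
Choose $\cA$ with $\ell(\cA)=\log\Lambda(F')$. By Proposition~\ref{propo:suff}, $E(\cA,F')$ is Stein. It is biholomorphic to $E(\cA,F)$, so Theorem~\ref{theo:main} applies.
\end{proof}

In particular, $\lambda(F)=1$ as soon as $F$ is holomorphically conjugate to an affine or a triangular automorphism. By \cite{RR}, this covers the automorphisms with a globally attracting fixed point; see \cite{Ko} for recent work on the degrees of such maps.

\subsection{Two examples in dimension three}

\begin{ex}\label{ex:henon}
Let $F(x,y,z)=(x+1,\,z,\,z^2+x-y)$, so that $\deg F^k=2^k$. The quotient of $\C^3$ by $F$ is a $\C^2$-bundle over $\C/\Z$. It is smoothly trivial, because every automorphism of $\C^2$ is isotopic to the identity. So $F$ is smoothly conjugate to a translation and lies in a smooth flow. By Corollaries~\ref{coro:flow} and~\ref{coro:conj}, it lies in no holomorphic flow and is not holomorphically conjugate to an affine map.
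\end{ex}

\begin{ex}
The conclusion $\lambda(F)=1$ in these corollaries cannot be strengthened to the boundedness of $\deg F^k$. Consider, on $\C\times\C^2$,
$$
F(x,y)=(x+1,A(x)y),\qquad A(x)=\begin{pmatrix}x&1\\1&0\end{pmatrix}.
$$
We have $\deg F^k=k+1$. Holomorphic vector bundles over $\C/\Z$ are trivial, so the system $Y(x+1)=A(x)Y(x)$ has an entire solution with values in $\mathrm{GL}_2(\C)$. The map $(x,y)\mapsto(x,Y(x)y)$ conjugates the translation $(x,y)\mapsto(x+1,y)$ to $F$. Hence $F$ lies in a holomorphic flow.
\end{ex}

\appendix

\section{The linear Pl\"unnecke--Ruzsa inequality}

The following inequality is known; see Lecouvey \cite{Le}. We include a proof, which follows the method of Petridis \cite{Pe}.

\begin{lem}\label{lem:ruzsa}
If $V,W,W'$ are non-zero finite dimensional subspaces of $\C[z]$, then $\dim V\cdot\dim WW'\leq\dim VW\cdot\dim VW'$.
\end{lem}

\begin{proof}
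Choose a non-zero subspace $Y\subset V$ which minimizes $K=\dim YW/\dim Y$. Let $b_1,\dots,b_r$ be a basis of $W'$, and set
$$
W'_i=\Span(b_1,\dots,b_i),\qquad Y_i=\{y\in Y : yb_i\in YW'_{i-1}\}.
$$
Then $\dim YW'_i-\dim YW'_{i-1}=\dim Y-\dim Y_i$. Since $Y_iWb_i\subset YWW'_{i-1}$, the minimality of $K$ gives
\begin{align*}
\dim YWW'_i-\dim YWW'_{i-1}&\leq\dim YW-\dim Y_iW\\
&\leq K(\dim Y-\dim Y_i).
\end{align*}
Summing over $i$, we get $\dim YWW'\leq K\dim YW'$. Thus $\dim WW'\leq K\dim VW'$, and $K\leq\dim VW/\dim V$.
\end{proof}

\section{Approximation on sublevel sets}

This is a statement of Bernstein--Walsh type, in the form needed in Section~\ref{sec:main}.

\begin{lem}\label{lem:approx}
Let $w\geq0$ be a continuous psh exhaustion function of an open set $U\subset\C^n$. Let $0<\theta\leq1$ and $U'=\{w<\theta/3\}$. There is a constant $C$ such that, for every bounded $h\in\cO(U')$ and every integer $k\geq0$, some $\tilde h\in\cO(U)$ satisfies
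$$
\|h-\tilde h\|_{\{w\leq\theta/6\}}\leq Ce^{-k\theta/12}\|h\|_{U'},\qquad\|\tilde h\|_{\{w\leq1/2\}}\leq Ce^k\|h\|_{U'} .
$$
\end{lem}

\begin{proof}
The open set $Z=\{(z,x)\in U\times\C : |x|<e^{-w(z)}\}$ is pseudoconvex. Its closed hypersurface $x=e^{-\theta/3}$ is a copy of $U'$. By Cartan's theorem B, the restriction $\cO(Z)\to\cO(U')$ is surjective, hence open. So there is a constant $C'$ such that every bounded $h$ has an extension to $Z$ which is bounded by $C'\|h\|_{U'}$ on the compact set
$$
\big(\{w\leq\theta/6\}\times\{|x|\leq e^{-\theta/4}\}\big)\ \cup\ \big(\{w\leq1/2\}\times\{|x|\leq e^{-1}\}\big).
$$
Write this extension as $\sum_{i\geq0}a_i(z)x^i$, with $a_i\in\cO(U)$. Cauchy's estimates give $|a_i|\leq C'e^{i\theta/4}\|h\|_{U'}$ on $\{w\leq\theta/6\}$ and $|a_i|\leq C'e^i\|h\|_{U'}$ on $\{w\leq1/2\}$. The function $\tilde h=\sum_{i\leq k}a_ie^{-i\theta/3}$ has the required properties.
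\end{proof}

\end{document}
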